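\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\IH}{I\!H}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Spec}{Spec}
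\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{On the exceptional tube domain and the realization problem of Gross}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1994, Gross attached to the tube domain of type $E_7$ a variation of Hodge structures with Hodge numbers $(1,27,27,1)$, and raised the problem of realizing it geometrically. Calabi--Yau threefolds with these periods have also been sought in connection with octonionic magic supergravity. We prove that they do not exist. The statement is local on the moduli space and involves no assumption on degenerations. The proof applies the minimal model program to a component of a type II degeneration, and excludes each outcome by means of the spinor geometry of the limiting Hodge structure.
\end{abstract}

\subjclass[2020]{Primary: 14J32, 14D07. Secondary: 14E30, 14G35.}
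\keywords{Calabi--Yau threefolds, exceptional tube domain, limiting mixed Hodge structures, log Calabi--Yau pairs}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article shows that the periods of a Calabi--Yau threefold are never parametrized by the Hermitian symmetric domain of type $E_7$. By a Calabi--Yau threefold we mean a smooth connected complex projective threefold $X$ with $K_X\simeq\Oc_X$ and $H^1(X,\Oc_X)=0$.

\subsection{The realization problem}

Over every irreducible tube domain of rank $n$, Gross \cite{Gro94} constructed a canonical real variation of Hodge structures of weight $n$. It has the formal properties of the middle cohomology of a complete family of Calabi--Yau $n$-folds. In \cite[\S 8]{Gro94} he asked for geometric realizations. The construction was extended by Sheng--Zuo \cite{SZ10}, and the resulting variations were classified by Friedman--Laza \cite{FL13}.

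For the classical domains, these variations can be extracted from the cohomology of abelian varieties. The remaining domain is
\[
\Dc=E_{7(-25)}/(E_6\cdot U(1)),\qquad \dim\Dc=27.
\]
Its canonical variation $\mathbb V$ comes from the representation of dimension $56$, and has Hodge numbers $(1,27,27,1)$. The natural candidate for a realization is therefore a Calabi--Yau threefold with $h^{2,1}=27$. The same domain is the scalar manifold of the octonionic magic supergravity of G\"unaydin--Sierra--Townsend \cite{GST83}. Whether this theory comes from a Calabi--Yau compactification is an old question in physics; see \cite{BF08} and \cite[\S 13]{GK22}.

The obstructions in the literature apply to particular families. As recalled in \cite{FL13}, Deligne observed that a Picard--Lefschetz transformation in the monodromy is such an obstruction. Gerkmann--Sheng--van Straten--Zuo \cite{GSSZ13} and Sheng--Xu--Zuo \cite{SXZ15} used characteristic subvarieties to disprove Dolgachev's conjectural realization in type $A$ by hyperplane arrangements.

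\subsection{Main result}

\begin{maintheorem}
Let $X$ be a Calabi--Yau threefold. There is no non-empty open subset of the Kuranishi space of $X$ over which the real variation of Hodge structures on $H^3$ is the pull-back of $\mathbb V$ by a holomorphic map to $\Dc$.
\end{maintheorem}

In particular, no type IIB compactification on a smooth Calabi--Yau threefold has the vector multiplet geometry of the octonionic magic theory, whatever the value of $h^{1,1}$.

The local form of the statement matters. If such an $X$ existed, its moduli space would only be a Zariski open subset of a finite, possibly ramified, cover of an arithmetic quotient of $\Dc$. The threefolds could acquire arbitrary canonical singularities along divisors in the interior. The theorem allows for all of this.

We make no claim on whether $\mathbb V$ is of geometric origin in a wider sense. That is expected, and is open; see the introduction of \cite{KLM26}.

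\subsection{Overview of the proof}

\subsubsection*{The boundary}
The moduli space of a hypothetical $X$ has a boundary divisor of dimension $26$, along which the limiting mixed Hodge structure has graded pieces $T$, $J$ and $T(-1)$. Here $T$ is of K3 type and of dimension $12$, and $J$ is a half-spin factor of its Kuga--Satake structure. Ten parameters move $T$ and $J$, and the other sixteen move only the extension class (Section~\ref{sec:boundary}).

\subsubsection*{Log Calabi--Yau pairs}
A minimal model of the degeneration is a singular version of the degenerations of Tyurin \cite{Tyu04,DHT17}. One of its components is a threefold $V$ with anticanonical K3 boundary and $\IH^3(V)=J$. With the K3 surface fixed, the intermediate Jacobians of these threefolds form an analogue of the integrable systems of \cite{DM96,IM07,Mar08}, and in our case this system is isotrivial. The minimal model program leaves two possibilities: either $J$ comes from a local system on a curve, or $V$ is Fano (Section~\ref{sec:pairs}).

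\subsubsection*{Curves}
A lemma on spinors shows that $J$ does not come from a finite local system of rank at most $7$ on $\PP^1$. We reduce to this situation by using the sixteen isotrivial parameters, together with bend-and-break, Castelnuovo's lemma and a collision of branch points (Section~\ref{sec:curves}).

\subsubsection*{Fano threefolds}
A second lemma on spinors shows that the K3 surface cannot move in $V$. Since it has Picard number $10$, Riemann--Roch leaves three explicit families. They are excluded by their Milnor numbers (Section~\ref{sec:fano}).

\section{The variation at the boundary}\label{sec:boundary}

From now on we assume that $X$ contradicts the Main Theorem. In this section we produce a boundary divisor of its moduli space, and collect the linear algebra of the limiting Hodge structure. Cohomology has rational coefficients. A property holds at a \emph{very general} point if it holds outside countably many proper analytic subsets.

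\subsection{Globalization}

Since $H^2(X,\Oc_X)=0$, a polarization extends to all small deformations of $X$. Hence $X$ belongs to a smooth projective family over a smooth connected quasi-projective variety $M$, which is a Kuranishi family at every point. Let $G_\R$ be the group $E_{7(-25)}$, acting on $H^3(X,\R)$.

\begin{lemma}\label{lem:global}
The group $G_\R$ comes from a $\Q$-subgroup $G$ of $\mathrm{Sp}(H^3(X))$ of $\Q$-rank $3$. After replacing $M$ by a finite \'etale cover, the period map is an \'etale morphism of algebraic varieties $M\to\Gamma\backslash\Dc$, with $\Gamma\subset G(\Q)$ neat and arithmetic.
\end{lemma}

\begin{proof}
We argue as in \cite[\S 1]{FL13}. By analytic continuation and local Torelli, the period map of the universal cover of $M$ is a local isomorphism to $\Dc$. The monodromy therefore preserves the compact dual of $\Dc$, whose stabilizer in the symplectic group has identity component $G_\C$.

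Let $G$ be the connected algebraic monodromy group. It is a non-trivial $\Q$-group contained in $G_\C$. By \cite{And92} it is normal in the generic Hodge group. The latter contains the Hodge circles of an open subset of $\Dc$, and these generate $G_\R$. Thus $G$ is a $\Q$-form of $G_\R$.

Its representation of dimension $56$ is defined over $\Q$, so its Tits algebra is trivial. Over a $p$-adic field, forms of $E_7$ are classified by this algebra, so $G$ is split at every finite place. By the Hasse principle \cite[Ch.~6]{PR94}, it is the group of $\Q$-rank $3$ of Baily \cite{Bai70}. The period map is algebraic by \cite{Bor72}.
\end{proof}

\subsection{The limiting mixed Hodge structure}

By the lemma, $\Dc$ has a rational boundary component $\Fc$ which is a domain of type IV and dimension $10$. The center of the unipotent radical of its stabilizer is a root group, with logarithm $N$. Under the corresponding $\mathrm{SL}_2$ and its centralizer,
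\begin{equation}\label{eq:branching}
H^3(X)=(\Q^2\otimes T)\oplus J,
\end{equation}
where $T$ is a quadratic space of signature $(2,10)$, and $J$ is a half-spin representation of $\Spin(T)$, of dimension $32$.

In a toroidal compactification \cite{AMRT} there is a boundary divisor over the quotient of $\Fc$. We normalize the compactification in the function field of $M$, and let $\Bc$ be a dense open subset of a divisor lying over this one. Then $\dim\Bc=26$. We will freely replace $\Bc$ by a variety \'etale over it. We write $\tau$ for the locally defined projection $\Bc\to\Fc$, and $B$ for a component of a very general fiber of $\tau$. Thus $B$ is an algebraic variety of dimension $16$.

Let $H$ be the limiting mixed Hodge structure at a point of $\Bc$, and let $\Omega$ generate $F^3H$. By \eqref{eq:branching},
\[
\Gr^W_2H=T,\qquad \Gr^W_3H=J,\qquad \Gr^W_4H=T(-1).
\]
The Hodge structures $T$ and $J$ depend only on $\tau$. The first is of K3 type, and the second has $h^{2,1}=h^{1,2}=16$. For very general $\tau$, their Hodge groups are the images of $\Spin(T)$, so both are absolutely irreducible. The quotient $Q=H/W_2H$ is a variation of mixed Hodge structures on $\Bc$.

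\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item The map $\xi\mapsto\nabla_\xi\Omega$ from $T_b\Bc$ to $Q_\C/F^3$ is injective.
\item For very general $b$, the only mixed Hodge substructures of $H$ are the steps of the weight filtration.
\end{enumerate}
\end{lemma}

\begin{proof}
The Kodaira--Spencer isomorphism $T_\Dc\simeq\Hom(F^3,\Gr_F^2)$ is homogeneous. It therefore extends to the logarithmic tangent bundle of the toroidal compactification \cite{Mum77}. The logarithmic normal vector sends $\Omega$ to $N\Omega$, which spans $\Gr_F^2W_2H$. This gives (1).

By (1), the class of the extension $Q$ is not constant along the fibers of $\tau$. Hence $Q$ is non-split for very general $b$, and so is its dual $W_3H$. As the graded pieces are irreducible, (2) follows.
\end{proof}

\subsection{Two lemmas on spinors}

The tangent space of $\Fc$ is the standard representation $\C^{10}$ of $\Spin(10)$, and $J^{2,1}$ is a half-spin representation. The Kodaira--Spencer map of $J$ is non-zero and equivariant. It is thus given by Clifford multiplication
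\[
\gamma(x)\colon J^{2,1}\longrightarrow J^{1,2}=(J^{2,1})^\vee,\qquad x\in\C^{10}.
\]
We also view $\gamma$ as a symmetric bilinear map $J^{2,1}\times J^{2,1}\to\C^{10}$.

\begin{lemma}\label{lem:spinor1}
Let $\mathfrak a\subset J^{2,1}\oplus J^{2,1}$ be a subspace of dimension at least $9$, such that
\[
\gamma(a,c')=\gamma(a',c)\qquad\text{for all }(a,c),(a',c')\in\mathfrak a.
\]
Then $\mathfrak a$ contains a non-zero pair $(a,c)$ with $a$ and $c$ linearly dependent.
\end{lemma}

\begin{proof}
Under $\Spin(8)$ we have $J^{2,1}=\mathbb S^+\oplus\mathbb S^-$, with quadratic spaces $\mathbb S^\pm$ of dimension $8$. Clifford multiplication by $y\in\C^8$ exchanges them, is self-adjoint, and has square $\langle y,y\rangle$. The components of $\gamma((p,q),(p',q'))$ are the linear combinations of
\begin{equation}\label{eq:gamma}
\langle p,p'\rangle,\qquad \langle q,q'\rangle,\qquad \langle yp,q'\rangle+\langle yp',q\rangle\quad(y\in\C^8).
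\end{equation}
For $z\in\C^8$, put $\ell_z(p,q)=q-zp$. The form $\langle\ell_z(\cdot),\ell_z(\cdot)\rangle$ is one of these combinations. Hence $(\ell_z,\ell_z)$ maps $\mathfrak a$ to an isotropic subspace of the symplectic space $\mathbb S^-\oplus\mathbb S^-$. Such a subspace has dimension at most $8$, so the kernel $\mathfrak a_z$ is non-zero.

Choose $z_0$ near which $\dim\mathfrak a_z$ is constant. The substitution $(p,q)\mapsto(p,q-z_0p)$ preserves the span of \eqref{eq:gamma}, so we may assume $z_0=0$. Take a local holomorphic section of $\mathfrak a_z$, non-zero at $0$. It has the form
\[
a(z)=(p(z),zp(z)),\qquad c(z)=(r(z),zr(z)).
\]
The identity $\gamma(a(0),c(z))=\gamma(a(z),c(0))$ gives $\langle yp(0),zr(z)\rangle=\langle yr(0),zp(z)\rangle$. To first order in $z$, this reads
\[
\langle p(0),(yz-zy)\,r(0)\rangle=0\qquad\text{for all }y,z\in\C^8.
\]
The operators $yz-zy$ span $\mathfrak{so}(\mathbb S^+)$. Therefore $p(0)\wedge r(0)=0$.
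\end{proof}

\begin{lemma}\label{lem:spinor2}
Let $K\subset\C^{10}$ have dimension at least $7$, and let $w\colon K\to J^{2,1}$ be a linear map with $\gamma(x)w(y)=\gamma(y)w(x)$ for all $x,y\in K$. Then $w$ is not injective.
\end{lemma}

\begin{proof}
The quadratic form has rank at least $4$ on $K$, so there are orthonormal $x,y,z\in K$. Computing in the Clifford algebra, we find $w(y)=xy\,w(x)$ and $w(z)=xz\,w(x)$. We also find
\[
w(z)=yz\,w(y)=yzxy\,w(x)=-xz\,w(x).
\]
Hence $w(x)=0$.
\end{proof}

\section{From the degeneration to a log Calabi--Yau pair}\label{sec:pairs}

In this section we realize $Q$ on one component of a minimal degeneration, and then simplify that component by the minimal model program. Algebraic constructions are made over an algebraic closure of $\C(\Bc)$ and spread out. Unless stated otherwise, we work over a very general $b\in\Bc$ and omit it from the notation. We use \cite{KM98} for birational geometry, and \cite{Sai90} for nearby cycles and the decomposition theorem.

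\subsection{Boundary pairs}

Let $Y$ be a normal projective threefold with quotient singularities outside a finite set, for instance a klt threefold. Then
\begin{equation}\label{eq:IH}
\IH^3(Y)=W_3H^3(Y_\reg).
\end{equation}
Indeed, restriction to the complement of the finite set is injective on $\IH^3$. The further restriction to $Y_\reg$ is injective because we remove curves from a rational homology manifold. Finally, $W_3H^3(Y_\reg)$ is the image of the cohomology of a resolution, whose other summands vanish on $Y_\reg$.

\begin{definition}\label{def:pair}
A \emph{boundary pair} is a family over $\Bc$ of projective plt threefold pairs $(V,D)$ with the following properties. We write $U=V_\reg\setminus D$.
\begin{enumerate}
\item[(P1)] The divisor $D$ is non-zero, reduced and $\Q$-Cartier, and $K_V+D\sim0$. Each component of $D$ is a K3 surface with Du Val singularities and transcendental Hodge structure $T$.
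\item[(P2)] There is an injective morphism of variations of mixed Hodge structures $Q\to H^3(U)$. It maps $J$ onto $W_3H^3(U)$, and $\Omega$ to the class of a generator of $H^0(K_V+D)$.
\item[(P3)] Every germ of $V\setminus D$ has a one-parameter smoothing with a relative holomorphic volume form that is exact on the Milnor fibers.
\end{enumerate}
\end{definition}

We denote the generator in (P2) by $\Omega$ too. As $K_V+D$ is Cartier, the pair is canonical and the different on $D$ is zero. In particular, only finitely many singular points of $V$ lie on $D$. Since K3 surfaces have $b_1=0$, equation \eqref{eq:IH} gives $\IH^3(V)=W_3H^3(U)=J$.

\begin{proposition}\label{prop:pair}
A boundary pair exists.
\end{proposition}

\begin{proof}
Restrict the family to curves transverse to $\Bc$. After semistable reduction, \cite[Thm.~1.1]{Fuj11} and its proof give a $\Q$-factorial projective model $\Xc$ with $K_\Xc\sim0$ near the special fiber $X_0$, with $X_0$ reduced and $(\Xc,X_0)$ dlt. We restrict it to a disc $\mathbb D$ with coordinate $t$, and let $\Omega_t$ generate $\omega_{\Xc/\mathbb D}$.

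By \cite[Thm.~A]{BJ17}, the square of the $L^2$ norm of $\Omega_t$ grows like $|\log|t||^d$, where $d$ is the dimension of the dual complex of $X_0$. By \cite{Sch73}, the same quantity for a generator of the extended Hodge bundle $F^3$ grows like $|\log|t||$. Hence $d=1$, and we may take $\Omega$ to be the limit of $\Omega_t$.

The components $V_i$ of $X_0$, with their double loci $D_i$, are thus plt pairs with $K_{V_i}+D_i\sim0$. Every double surface $S$ has Du Val singularities and $K_S\sim0$. At a codimension one point of $S\subset V_i\cap V_j$, both components are smooth, since the different vanishes. There the index-one cover of $V_j$ is \'etale in codimension one over $V_i$, and the preimage of $V_i$ is normal. By purity the cover is trivial, so $V_j$ is Cartier and $\Xc$ is smooth at this point.

Let $Z\subset X_0$ be the locus where the family is not semistable. We have shown that $\dim Z\leq1$ and that each $Z\cap S$ is finite. The residue $H\to H^2(S\setminus Z)(-1)$ sends $\Omega$ to the $2$-form of $S$. So the transcendental Hodge structure of $S$ is $T$. As $\dim T=12$, the surface $S$ is not abelian, and is a K3 surface. This proves (P1) for every component. Let $\psi$ be the complex of nearby cycles on $X_0$.

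\smallskip
\noindent\emph{The restriction $H\to H^3(Z,\psi)$ is zero.}
Choose a semistable model $\Yc$ dominating a base change of the blow-up of $\Xc$ along $Z$. The preimage of $Z$ is a union $Y_Z$ of components of the special fiber $Y_0$. The complex $\Omega^\bullet_{\Yc/\mathbb D}(\log Y_0)\otimes\Oc_{Y_Z}$ computes $H^\bullet(Z,\psi)$. Since $Z$ contains no log canonical center, $\Omega_t$ vanishes along $Y_Z$. The kernel of the restriction is therefore a mixed Hodge substructure containing $\Omega$. By Lemma~\ref{lem:limit}, it is all of $H$.

Restricting further to the stalks of $\psi$ gives (P3). By duality, $H^3_Z(X_0,\psi)\to H$ is zero as well, so $H$ injects into $H^3(X_0\setminus Z,\psi)$.

\smallskip
\noindent\emph{Choice of the component.}
Put $U_i=V_i\setminus(D_i\cup Z)$. The kernel of $H^3(X_0\setminus Z,\psi)\to\bigoplus H^3(U_i)$ is a quotient of the sum of the groups $H^2$ of the vanishing circle bundles over the surfaces $S\setminus Z$. Since $H^1(S\setminus Z)=0$, these are quotients of the $H^2(S\setminus Z)$, and are pure of weight $2$. The groups $H^3(U_i)$ have weights at least $3$. Hence $Q$ injects into $\bigoplus H^3(U_i)$. Every non-zero substructure of $Q$ contains $J$, so $Q$ injects into a single $H^3(U_i)$. This map is flat over $\Bc$, and sends $\Omega$ to the volume form.

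\smallskip
\noindent\emph{The component has no further cohomology in weight $3$.}
Consider the monodromy weight filtration on the perverse sheaf $\psi[3]$. Its graded piece $\Gr_3$ contains the intersection complexes of the $V_i$ as direct summands. At a general point of a curve in $Z$, the family is transversally a smoothing of a Du Val singularity, so the local monodromy is finite. It follows that $\Gr_2$ and $\Gr_4$ are sums of intersection complexes of double surfaces and of sheaves supported at points.

The weight spectral sequence identifies $\Gr^W_3H$ with the homology of
\[
H^{-1}(X_0,\Gr_4)\longrightarrow H^0(X_0,\Gr_3)\longrightarrow H^1(X_0,\Gr_2).
\]
The outer terms vanish, because K3 surfaces have no odd cohomology. Thus $\IH^3(V_i)$ is a summand of $J$. This completes the proof of (P2).
\end{proof}

\subsection{Classes with support}

Given a boundary pair, we fix a resolution $\wt V\to V$ on which the strict transform $\wt D$ is smooth. We take it to be an isomorphism over $U$, and to be the minimal crepant resolution away from finitely many points of $V$. Let $E$ be its exceptional locus. The curves in $E\cap\wt D$ are rational, and $J$ is the quotient of $H^3(\wt V)$ by the classes supported on $E$.

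The form $\Omega$ has poles only along $\wt D$, and its residue generates a copy of $T(-1)$ in $H^2(\wt D)(-1)$. The preimage of this copy in $H^3(\wt V\setminus\wt D)$ is an extension
\[
0\longrightarrow H^3(\wt V)\longrightarrow\wt Q\longrightarrow T(-1)\longrightarrow0,
\]
whose push-out to $J$ is $Q$.

\begin{lemma}\label{lem:support}
Let $Z\subset\wt V$ be a closed subset containing no component of $\wt D$. Let $H_Z\subset H^3(\wt V)$ be the subspace of classes supported on $Z$, and let $g$ be the sum of the geometric genera of the curves in $Z\cap\wt D$. Then there is a Hodge substructure $H'\subset H_Z$, of codimension at most $2g$, such that the push-out of $\wt Q$ to $H^3(\wt V)/H'^\perp$ splits. In particular, $H_Z\neq H^3(\wt V)$ if $g\leq1$.
\end{lemma}

\begin{proof}
Apply $W_3$ to the exact sequence
\[
H^2_{Z\cap\wt D}(\wt D)\longrightarrow H^3_Z(\wt V,\wt D)\longrightarrow H^3_Z(\wt V)\longrightarrow H^3_{Z\cap\wt D}(\wt D).
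\]
The first term is of type $(1,1)$, the third becomes pure of weight $3$, and the last acquires dimension $2g$. Let $H'$ be the image of $W_3H^3_Z(\wt V,\wt D)$ in $H^3(\wt V)$.

The dual $\wt Q^\vee(-3)$ is a quotient of $H^3(\wt V,\wt D)$, and is an extension of $H^3(\wt V)$ by $T$. The image of $W_3H^3_Z(\wt V,\wt D)$ in it meets $T$ trivially, because $T$ has no Hodge classes. This image splits the extension over $H'$, which is the first assertion.

If $H_Z=H^3(\wt V)$ and $g\leq1$, then $\wt Q$ is induced from an extension by $H'^\perp$, which has dimension at most $2$ and so maps to zero in $J$. Then $Q$ would split, contrary to Lemma~\ref{lem:limit}.
\end{proof}

\subsection{The minimal model program}

We call a $\Q$-local system on an open subset of a smooth projective curve \emph{finite} if its monodromy group is finite.

\begin{proposition}\label{prop:mmp}
There are a boundary pair $(V,D)$ and a contraction $f\colon V\to Y$, with $D$ relatively ample, for which one of the following holds.
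\begin{enumerate}
\item[(A)] We have $\dim Y\geq2$ and $J=\IH^1(C,\Lc)(-1)$, where $C$ is the normalization of a curve in $Y$ and $\Lc$ is finite of rank $1$.
\item[(B)] The map $f$ is a del Pezzo fibration over $C=Y=\PP^1$, and $J=\IH^1(C,\Lc)(-1)$, where $\Lc$ is finite and irreducible of rank at most $8$.
\item[(C)] The variety $Y$ is a point.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from a boundary pair, and run the $K_V$-minimal model program without passing to a $\Q$-factorialization \cite[\S 4.9]{Fuj17}. Since $K_V\sim-D$, it ends with a contraction of fiber type.

A birational step has the form $V\to Y\leftarrow V^+$. Here $D$ is ample over $Y$, the second map is small, and $-D^+$ is ample over $Y$. No component of $D$ is contracted, since K3 surfaces are not uniruled. The step is crepant for the pairs, so it preserves (P1). Every positive-dimensional fiber of $V\to Y$ meets $D$, and every positive-dimensional fiber of $V^+\to Y$ lies in $D^+$. Hence $V^+\setminus D^+$ is an open subset of $V\setminus D$, and (P3) is preserved. The map $J=W_3H^3(U)\to W_3H^3(U^+)$ is surjective. If it is non-zero, then (P2) is preserved too.

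We thus reach a boundary pair and a contraction $f\colon V\to Y$ which is of fiber type, or is birational with $\IH^3(Y)=W_3H^3(U^+)=0$. Assume that $Y$ is not a point. Since $J=\IH^3(V)$ is irreducible, it comes from a single simple summand in the decomposition theorem for $f$. We examine the support of that summand.

The support is not a point. Otherwise $H^3(\wt V)$ would be supported on the union $Z$ of $E$ and a fiber of $\wt V\to Y$. On each component of $D$, the map $f$ is generically finite, or else $D$ is irreducible and $f|_D$ is a genus one fibration. So Lemma~\ref{lem:support} applies with $g\leq1$, and gives a contradiction.

If $\dim Y\geq2$, the support is not $Y$. This is clear when $f$ is birational. When $f$ is a conic bundle, the contributions would be $\IH^1(Y)(-1)$ and $\IH^3(Y)$, which vanish because a K3 surface dominates $Y$.

The support is therefore a curve, with normalization $C$. If $\dim Y\geq2$, we cut by a general transverse slice and obtain a surface with Du Val singularities on which $-K$ is relatively ample.
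\begin{itemize}
\item If $f$ is birational, the components of the fiber are $(-1)$-curves on the minimal resolution. There is only one, since two of them joined by a chain of $(-2)$-curves would not span a negative definite lattice. Thus $\Lc$ is trivial of rank $1$.
\item If $f$ is a conic bundle, the fiber has anticanonical degree $2$ and must be reducible. Its two components are $(-1)$-curves on the minimal resolution, and their difference spans $\Lc$.
\end{itemize}
If $\dim Y=1$, then $Y=\PP^1$, again because a K3 surface dominates it. In that case $\Lc$ is a summand of the orthogonal complement of the canonical class in $H^2$ of the general fiber, a Du Val del Pezzo surface.
\end{proof}

\section{Cohomology carried by a curve}\label{sec:curves}

In this section we exclude cases (A) and (B) of Proposition~\ref{prop:mmp}. We first treat local systems of small rank on the line, using only the variation of $J$ over $\Fc$. The other cases are reduced to this one by moving along $B$.

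\subsection{Local systems of small rank on the line}

\begin{proposition}\label{prop:rank7}
For very general $\tau\in\Fc$, the Hodge structure $J(1)$ is not isomorphic to $\IH^1(\PP^1,\Lc)$ for any finite local system $\Lc$ of rank at most $7$.
\end{proposition}

\begin{proof}
Finite local systems form countably many families, obtained by moving the set $\Delta$ of branch points. In each family there are countably many identifications of $\IH^1$ with the vector space $J$. If the statement fails, Sard's theorem gives an $\Lc$ with $\IH^1(\PP^1,\Lc)=J(1)$ for which every tangent vector to $\Fc$ is induced by a deformation $\kappa\in H^1(T_{\PP^1}(-\Delta))$ of the branch points.

Let $\pi\colon C'\to\PP^1$ be the Galois cover trivializing $\Lc$, with group $A$, and let $\Lambda$ be the fiber of $\Lc$. The vector bundle $\mathcal N=(\pi_*\omega_{C'}\otimes\Lambda)^A$ has rank at most $7$, and $H^0(\mathcal N)=J^{2,1}$. An invariant scalar product on $\Lambda$ gives a symmetric $\Oc$-bilinear pairing
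\[
(\ ,\ )\colon\mathcal N\times\mathcal N\longrightarrow\omega_{\PP^1}^{2}(\Delta).
\]
By the usual formula for the differential of the period map of $C'$, the variation along $\kappa$ is the quadratic form $\langle\kappa,(a,c)\rangle$ on $J^{2,1}$. Consequently $\gamma(a,c)$ depends only on $(a,c)$.

Let $x_0,x_1$ be a basis of $H^0(\Oc(1))$, and put
\[
\mathfrak a=\{(x_0u,x_1u)\mid u\in H^0(\mathcal N(-1))\}.
\]
This space has dimension at least $16-7=9$. It satisfies the hypothesis of Lemma~\ref{lem:spinor1}, because the pairing is symmetric and $\Oc$-bilinear. But $x_0u$ and $x_1u$ are linearly independent whenever $u\neq0$, a contradiction.
\end{proof}

\subsection{Variation of the curve}

We are left with case (A), and with case (B) in rank $8$. In the latter, the general fiber of $f$ is a smooth del Pezzo surface of degree $1$. Let $g$ be the genus of $C$, and let $\Delta\subset C$ be the set of the $n$ points where $\Lc$ has non-trivial local monodromy.

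\begin{lemma}\label{lem:moduli}
The image of the moduli map $B\to M_{g,n}$ of $(C,\Delta)$ has dimension at least $14$. In case (B), it has dimension at least $15$.
\end{lemma}

\begin{proof}
We call \emph{lines} the $(-1)$-curves in $\wt V$ over a general point of $C$. In case (A) there are one or two of them, by the proof of Proposition~\ref{prop:mmp}. In case (B) there are $240$. Let $\Sigma$ be the smooth projective model of a component of the curve of lines. The monodromy on the lines factors through that of $\Lc$, so $\Sigma\to C$ is unramified outside $\Delta$.

The class of a line has non-zero projection to $\Lc$. The cylinder map $H^1(\Sigma)(-1)\to H^3(\wt V)$ is therefore surjective modulo the classes supported on $E$. Each line meets $\wt D$ transversally in one point. This gives a map $\varphi\colon\Sigma\to S$, where $S$ is the smooth minimal model of a component of $D$.

By the Torelli theorem, we may assume that $S$ and the residue $\sigma$ of $\Omega$ are constant along $B$. For a tangent vector $\xi$ to $B$, contracting $\sigma$ with the variation of $\varphi$ gives a holomorphic $1$-form $\nu_\xi$ on $\Sigma$. We claim that
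\begin{equation}\label{eq:nu}
\nu_\xi\neq0\qquad\text{if }\xi\neq0.
\end{equation}
The class $\nabla_\xi\Omega$ lies in $H^3(\wt V,\C)$, and is non-zero by Lemma~\ref{lem:limit}. By Lemma~\ref{lem:support} with $Z=E$ and $g=0$, it is orthogonal to the classes supported on $E$. Hence it pairs non-trivially with the $3$-cycle swept out by the lines over some loop $\alpha\subset\Sigma$.

This cycle meets $\wt D$ along $\varphi(\alpha)$, which bounds a $2$-chain $\beta$ in $\wt D$. Replace a neighborhood of the intersection by the tube over $\beta$. The period of $\Omega$ on the resulting cycle is $\pm2\pi i\int_\beta\sigma$, since $\Omega$ vanishes on the complex surface swept out by the lines. Its derivative along $\xi$ is $\pm2\pi i\int_\alpha\nu_\xi$. This proves \eqref{eq:nu}.

Let $B'$ be a component of a general fiber of the moduli map, and assume $\dim B'>0$. After a finite cover, $\Sigma$ is constant over $B'$, and we obtain $\varphi\colon\Sigma\times B'\to S$. By \eqref{eq:nu}, this map is dominant, and the maps $\varphi(\cdot,b)$ vary in every direction. For very general $(p,b)$, the point $\varphi(p,b)$ lies on no rational curve. By bend-and-break \cite[Cor.~1.7]{KM98}, the map $\varphi(p,\cdot)\colon B'\to S$ is then generically finite. Thus $\dim B'\leq2$.

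Suppose that $\dim B'=2$ in case (B). Let $\partial_1,\partial_2$ be a tangent basis at a general point, with associated forms $\nu_1,\nu_2$. The holomorphic function $c=\sigma(\partial_1\varphi,\partial_2\varphi)$ on $\Sigma$ is a non-zero constant. We have $f\circ\varphi(\cdot,b)=h_b\circ\pi$, for a fixed cover $\pi\colon\Sigma\to\PP^1$ and some $h_b\in\mathrm{PGL}_2$. We may take $h_b$ to be the identity at the chosen point.

Let $x$ be an affine coordinate on $\PP^1$, and put $v_i=\partial_ih_b(x)$. Evaluating the identity $f^*dx\wedge\sigma=0$ on $\partial_1$, $\partial_2$ and the tangent line of $\Sigma$ gives
\[
c\,\pi^*dx=\pm\big((\pi^*v_1)\,\nu_2-(\pi^*v_2)\,\nu_1\big).
\]
Now take the trace to $\PP^1$. The holomorphic forms $\nu_i$ have trace zero, so $c=0$. This contradiction shows that $\dim B'\leq1$.
\end{proof}

\subsection{Reduction to small rank}

\begin{proposition}\label{prop:A}
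Case (A) does not occur.
\end{proposition}

\begin{proof}
The system $\Lc$ corresponds to a line bundle $\eta$ with $\eta^2=\Oc_C(\Delta)$, and $J^{2,1}=H^0(\omega_C\otimes\eta)$. Either $\Lc$ is trivial and $g=16$, or $g-1+n/2=16$. In both cases,
\[
\deg(\omega_C\otimes\eta)\leq32,\qquad h^0(\omega_C^2(\Delta))=3g-3+n\leq48.
\]
The codifferential of the period map of $\IH^1(C,\Lc)$ is the multiplication
\[
\Sym^2H^0(\omega_C\otimes\eta)\longrightarrow H^0(\omega_C^2(\Delta)).
\]
Since $J$ is constant along $B$, Lemma~\ref{lem:moduli} shows that this map has rank at most $48-14=34$.

Let $C'\subset\PP^{15}$ be the image of $C$ under $|\omega_C\otimes\eta|$, and let $d$ be its degree. A general hyperplane section of $C'$ imposes at least $\min(d,29)$ conditions on quadrics \cite[Ch.~III]{ACGH85}. The rank above is therefore at least $16+\min(d,29)$, and $d\leq18$.

By Castelnuovo's bound, $C'$ has geometric genus at most $3$, and hence gonality at most $3$. As $d\geq15$, the map $C\to C'$ has degree at most $2$. We obtain $\pi\colon C\to\PP^1$ of degree at most $6$. Then $J(1)=\IH^1(\PP^1,\pi_*\Lc)$ contradicts Proposition~\ref{prop:rank7}.
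\end{proof}

\begin{proposition}\label{prop:B}
Case (B) does not occur.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:rank7}, the rank of $\Lc$ is $8$. For a finite local system of rank $8$ on $\PP^1$, with local monodromies $m_p$ and with invariants of dimension $e$, we have
\begin{equation}\label{eq:euler}
\dim\IH^1=\sum_p\rk(1-m_p)-16+2e.
\end{equation}
For $\Lc$ we have $e=0$, so the sum equals $48$.

By Lemma~\ref{lem:moduli}, some $18$ points of $\Delta$ define a dominant map $B\to M_{0,18}$. Hence there is a curve in $B$ along which $(\PP^1,\Delta)$ tends to a stable curve with a node separating these points into two groups of nine.

Consider the limiting admissible cover of the Galois cover trivializing $\Lc$. It defines a finite local system $\Lc_j$ of rank $8$ on each component $P_j$ of the stable curve. The monodromy at a node is a product of the local monodromies of the points lying beyond that node. The weight one graded piece of the limit of $\IH^1(\PP^1,\Lc)$ is $\bigoplus_j\IH^1(P_j,\Lc_j)$. Our variation is constant and irreducible, so
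\[
J(1)=\IH^1(P_j,\Lc_j)\qquad\text{for one index }j.
\]

One of the two groups of nine points lies beyond a single node of $P_j$. The points beyond this node contributed at least $9$ to the sum in \eqref{eq:euler}, whereas the node contributes at most $8$. No other contribution increases, because $\rk(1-mm')\leq\rk(1-m)+\rk(1-m')$. The sum for $\Lc_j$ is thus at most $47$, and \eqref{eq:euler} forces $e\geq1$. Removing the invariants of $\Lc_j$ does not change $\IH^1$, and leaves a system of rank at most $7$. This contradicts Proposition~\ref{prop:rank7}.
\end{proof}

\section{The Fano case}\label{sec:fano}

In this section we exclude case (C), and finish the proof of the Main Theorem. The boundary is now ample, so it is a single K3 surface $S$. Let $s\in H^0(V,\Oc_V(S))$ be its equation, and let $L$ be the ample Weil divisor class $S|_S$. The restriction sequences \cite[Prop.~5.26]{KM98} and Kawamata--Viehweg vanishing give
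\begin{equation}\label{eq:rings}
R(V,S)/(s)=R(S,L),
\end{equation}
where $R$ denotes the section ring.

\subsection{The anticanonical divisor does not move}

\begin{proposition}\label{prop:pencil}
We have $H^0(S,L)=0$.
\end{proposition}

\begin{proof}
Otherwise, by \eqref{eq:rings}, we can choose over $\Bc$ a second section $s'$ of $\Oc_V(S)$. For $u\in\C$, put
\[
S_u=\{s+us'=0\},\qquad \Omega_u=\frac{s\,\Omega}{s+us'}.
\]
For general $u$, the pair $(V,S_u)$ is plt and $S_u$ is a K3 surface with Du Val singularities. Let $T_u$ be its transcendental Hodge structure. The group $H^3(V_\reg\setminus S_u)$ has $W_3=J$ and $F^3=\C\Omega_u$. As before, $\Omega_u$ lies in a substructure which is an extension of $T_u(-1)$ by $J$.

A compact $3$-cycle in $U$ avoids $S_u$ for small $u$, and the period of $\Omega_u$ on it is holomorphic in $(b,u)$. By Lemma~\ref{lem:limit}, the map
\begin{equation}\label{eq:immersion}
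T_b\Bc\longrightarrow\Gr_F^2H^3(V_\reg\setminus S_u),\qquad \xi\longmapsto\nabla_\xi\Omega_u,
\end{equation}
is therefore injective for small general $u$. We fix a very general $(b,u)$ with $u$ small.

\smallskip
\noindent\emph{Some deformation fixes both K3 surfaces.}
Let $K\subset T_b\Bc$ be the kernel of the differential of the period map of $S_u$. Polarized K3 surfaces have $19$ moduli, so $\dim K\geq7$. On $K$, the map \eqref{eq:immersion} is an injection $w\colon K\to J^{2,1}$. Kodaira--Spencer operators commute, whence
\[
\gamma(d\tau(\xi))\,w(\xi')=\gamma(d\tau(\xi'))\,w(\xi)\qquad(\xi,\xi'\in K).
\]
By Lemma~\ref{lem:spinor2}, the map $d\tau$ is not injective on $K$. The period maps of $S$ and $S_u$ are algebraic. So there is an algebraic curve $B'\subset\Bc$ through $b$ along which, after a finite cover, $J$ and $T_u$ are constant.

\smallskip
\noindent\emph{The pencil is isotrivial.}
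By \eqref{eq:immersion}, the admissible extension of $T_u(-1)$ by $J$ is not constant over $B'$. Its monodromy is a morphism of mixed Hodge structures
\[
H_1(B')\longrightarrow\Hom(T_u(-1),J),
\]
which is non-zero by the theorem of the fixed part. Thus $J\otimes T_u$ has a non-zero Hodge substructure of level one.

The kernel of the projection of Hodge groups $\Hg(J\oplus T_u)\to\Hg(T_u)$ is a normal subgroup of $\Hg(J)$. If it were all of $\Hg(J)$, every substructure of $J\otimes T_u$ would be $J\otimes T'$ for some substructure $T'\subset T_u$. Then $J\otimes T_u$ would be irreducible of level three. The kernel is therefore finite, and $\mathfrak{so}(T)$, with its Hodge structure, is an ideal of the Lie algebra of $\Hg(T_u)$.

By Zarhin \cite{Zar83}, the group $\Hg(T_u)$ is the restriction of scalars of the full special orthogonal or unitary group over the endomorphism field of $T_u$. It has an absolutely simple $\Q$-factor of type $D_6$ only if this field is $\Q$ and $\dim T_u=12$. We conclude that $\bigwedge^2T_u\simeq\bigwedge^2T$. For fixed $b$, this leaves countably many period points for $S_u$. Hence the periods of $S_u$ are independent of $u$.

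\smallskip
\noindent\emph{Conclusion.}
Resolve $V$ and the pencil, without modifying $U$, to obtain $\rho\colon V'\to\PP^1$ with $V'$ smooth. The only Hodge isometries of $T_u$ are $\pm1$. The transcendental part of $R^2\rho_*\Q$ is therefore generically $T_u\otimes\chi$, with $\chi$ finite of rank one. Since $h^{3,0}(V')=0$, the summand $T_u\otimes\IH^1(\PP^1,\chi)$ of $H^3(V')$ vanishes.

Let $\A^1$ be the complement of $u=0$. Then $\IH^1(\A^1,\chi)$ is pure of weight $2$, and the decomposition theorem makes $T_u\otimes\IH^1(\A^1,\chi)$ a direct summand of $H^3(\rho^{-1}(\A^1))$. The other summands come from algebraic classes on the fibers, or are supported at points and occur in $H^3(V')$. They all have $F^3=0$. So $\Omega$ lies in a pure substructure of weight $4$. Restricting to $U$, we contradict (P2) and Lemma~\ref{lem:limit}.
\end{proof}

\subsection{Three families of K3 surfaces}

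The first two families below appear in the lists of Reid and Iano-Fletcher \cite{IF00}.

\begin{proposition}\label{prop:cones}
The cone $\widehat S=\Spec R(S,L)$ is smooth outside its vertex, and is one of the following:
\begin{enumerate}
\item a general hypersurface of degree $14$ in $\A^4$, with weights $(2,2,3,7)$;
\item a general complete intersection of degrees $(6,6)$ in $\A^5$, with weights $(2,2,2,3,3)$;
\item the quotient by $\pm\mathrm{id}$ of a general hypersurface $w^2=z^4+a_4(x,y)z^2+a_8(x,y)$ in $\A^4$, with weights $(1,1,2,4)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The minimal resolution of $S$ has Picard number $22-12=10$. The singularities of $S$ thus have total rank at most $9$. On the resolution, $L$ is represented by the integral class $\wt L=L-\sum_x\varpi_x$. Here $\varpi_x$ is zero if $L$ is Cartier at $x$, and is otherwise the minuscule weight given by the local class of $L$. Riemann--Roch and vanishing give
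\[
0=h^0(S,L)=2+\frac12\Big(L^2-\sum_x|\varpi_x|^2\Big),\qquad\text{so}\qquad\sum_x|\varpi_x|^2=4+L^2>4.
\]
The norms of the minuscule weights are $j(r+1-j)/(r+1)$ for $A_r$, then $1$ or $r/4$ for $D_r$, then $4/3$ for $E_6$ and $3/2$ for $E_7$. For a singularity of rank $r$, the difference $r/2-|\varpi_x|^2$ is $0$ at a non-Cartier $A_1$, is $1/3$ at a non-Cartier $A_2$, and is at least $1/2$ in all other cases. Only two baskets remain, with $L$ non-Cartier at every singular point:
\[
9A_1,\quad L^2=\tfrac12;\qquad\qquad 7A_1+A_2,\quad L^2=\tfrac16.
\]

We next determine the N\'eron--Severi lattice. Let $E_i$ be the curves over the $A_1$ points. No half-sum of four of them is integral, since it would be a root orthogonal to $L$ and outside the lattice of exceptional curves.

For the first basket, the lattice is an even overlattice of $\langle2L\rangle\oplus A_1^9$ containing $\wt L$. Modulo $\wt L$ and this sublattice, its elements are half-sums of $0$ or $8$ of the $E_i$. Two distinct half-sums of eight curves cannot both occur, as their difference would have square $-1$. This leaves two lattices.

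For the second basket, the lattice is an even overlattice of $\langle6L\rangle\oplus A_1^7\oplus A_2$. It is generated over this sublattice by $\wt L$. Indeed, adding $\wt L$ already makes it unimodular at $3$, and a further element at $2$ would produce a half-sum of four curves.

Each of the three lattices has rank $10$, so it has a unique primitive embedding in the K3 lattice \cite[Thm.~1.14.4]{Nik80}. By the Torelli theorem, the corresponding pairs $(S,L)$ form a family of dimension $10$, irreducible up to complex conjugation. Since $\tau$ is very general, our pair is a very general member.

It remains to recognize these families. In each of (1)--(3), the cone is smooth outside its vertex, the volume form has weight zero, and there are no functions of degree $1$. The quotient by $\C^\times$ has the second basket in case (1), and the first basket in cases (2) and (3). Counting coefficients modulo coordinate changes gives
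\[
16-6=10,\qquad 26-16=10,\qquad 14-4=10
\]
moduli. The punctured cone is simply connected in case (2), and has fundamental group of order $2$ in case (3). Accordingly, the class group of the surface has torsion only in the latter case, so the two lattices differ. The three families are stable under complex conjugation, and hence account for all possibilities.
\end{proof}

\subsection{Milnor numbers and the end of the proof}

We use two facts on smoothings.

The first is that \emph{a relative volume form on a smoothing of a singular isolated complete intersection threefold germ is not exact on the Milnor fibers}. To see this, realize the smoothing as a pull-back of a family $h$ with smooth total space, to which the form extends. By Greuel \cite{Gre75}, the module $h_*\omega_h/dh_*\Omega^2_h$ is free, and at a smooth fiber it computes $H^3$ of the Milnor fiber; see also \cite[Ch.~8]{Loo84}. The image of $\Omega^3_h$ in $\omega_h$ vanishes at the singular point. A generator of $\omega_h$ thus defines a section of the free module which is non-zero at the origin, and so at all nearby points.

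The second is due to Schlessinger \cite{Sch71}. Suppose that a finite group acts on an isolated hypersurface singularity of dimension $3$, freely outside the singular point. Then \emph{every deformation of the quotient is the quotient of an equivariant deformation}. Indeed, both germs have depth $3$, so their deformations are those of the punctured germs, and \'etale covers lift uniquely. The same holds for graded deformations. In particular, the first fact also applies to such quotients.

\begin{proof}[Proof of the Main Theorem]
By Propositions~\ref{prop:mmp}, \ref{prop:A} and \ref{prop:B}, there is a boundary pair $(V,S)$ with $S$ ample. By \eqref{eq:rings}, the map $s\colon\Spec R(V,S)\to\A^1$ is a graded flat deformation of one of the cones $\widehat S$ of Proposition~\ref{prop:cones}. Its fiber over $1$ is $V\setminus S$.

The singularities of $V\setminus S$ are therefore isolated. They are complete intersections, except possibly for one point in case (3), which is the quotient by $\pm\mathrm{id}$ of an isolated hypersurface singularity. By (P3) and the two facts above, there are no such points. Hence $V\setminus S$ is smooth, and is diffeomorphic to the Milnor fiber of $\widehat S$. Its third Betti number is as follows.
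\begin{enumerate}
\item It is $(7-1)^2(\frac{14}3-1)(2-1)=132$.
\item The Milnor fiber is a $(\mathbb Z/2)^2$-cover of $\A^3$, branched along two general affine cubic surfaces. Each has Euler characteristic $9$, and their intersection has Euler characteristic $-27$. So $\chi=4-2\cdot9-2\cdot9-27=-59$, and $b_3=60$.
\item The hypersurface has Milnor number $7\cdot7\cdot3=147$, and the involution acts freely on its Milnor fiber. So $\chi=-73$, and $b_3=74$.
\end{enumerate}

On the other hand, $\Spec R(V,S)$ is now smooth outside its vertex, so $V$ and $S$ are rational homology manifolds. The Gysin sequence
\[
H^3(V)\longrightarrow H^3(V\setminus S)\longrightarrow H^2(S)(-1)
\]
gives $b_3(V\setminus S)\leq32+13=45$. This contradiction proves the theorem.
\end{proof}

\end{document}
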